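\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Singularity of random symmetric matrices -- sharp asymptotics by exchanging rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

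\begin{document}
\maketitle

\begin{abstract}
Let $M_n$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent uniform signs. Two of its rows agree up to sign with probability about $n^22^{-n}$, and this is expected to be the main cause of singularity. The strongest upper bound so far, due to OpenAI (2026), is $2^{-n+o(n)}$. We prove that $M_n$ is singular with probability $n(n-1)2^{-n}+O(2^{-n})$. The proof treats a singular matrix as a Gram matrix in an integral lattice, and exchanges a few of its rows so as to force a large square factor into a determinant.
\end{abstract}

\section{Introduction}

How likely is a random matrix of signs to be singular? When all $n^2$ entries are independent, Koml\'os \cite{Kom} showed that the probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} that it is exponentially small. After improvements in \cite{TV,BVW}, Tikhomirov \cite{Tik} obtained the rate $(1/2+o(1))^n$. Hu, Song and Wu \cite{HSW} recently established the asymptotic formula $(2+o(1))n^22^{-n}$.

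The symmetric problem has been harder. Let $M_n$ be symmetric, with independent uniform signs on and above the diagonal, and put $q_n=\Pr[\det M_n=0]$. Costello, Tao and Vu \cite{CTV} proved $q_n\le n^{-1/8+o(1)}$. Nguyen \cite{Ng} proved superpolynomial decay, and Vershynin \cite{Ver} proved $q_n=O(2^{-n^c})$. Ferber and Jain \cite{FJ} introduced a combinatorial method which gives $q_n\le2^{-n^{1/4}\sqrt{\log n}/1000}$. This was improved in \cite{CMMM,JSS,CJMS1}, and Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} then reached $e^{-cn}$; Liang, Yu and Yu \cite{LYY} gave another proof, for general entries. In October 2026, a preprint of OpenAI \cite{OAI} determined the exponential rate:
\[q_n=2^{-n+o(n)}.\]

In the other direction, each of the $n(n-1)$ events that two given rows are equal, or opposite, has probability $2^{-n}$. This suggests the following sharp form of the conjecture.

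\begin{conjecture}\label{conj}
$q_n=(1+o(1))n^22^{-n}$.
\end{conjecture}

We prove this, with a relative error of order $n^{-2}$ around the natural main term.

\begin{theorem}\label{main}
We have $q_n=n(n-1)2^{-n}+O(2^{-n})$. Moreover, the probability that $M_n$ is singular although no two of its rows agree up to sign is $O(2^{-n})$.
\end{theorem}

\begin{remark}
We do not expect $O(2^{-n})$ to be the true order of the error, which should be exponentially smaller. The proof builds on the preprint \cite{OAI}. The results taken from it without proof are stated as Theorems \ref{potential} and \ref{cover}. Its main theorem is not used.
\end{remark}

\subsection{Outline of the proof and comparison with previous work}

Deleting a row and column from a singular matrix typically leaves a nonsingular matrix $B$. So $q_n$ is governed by the expected number of columns $z$ that complete $B$ to a singular matrix. Copies of the columns of $B$ produce the main term. We must show that there are only $O(1)$ other completions on average.

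The bound $2^{o(n)}$ for this average is proved in \cite{OAI}, by observing that a completion is isotropic in the discriminant group of $B$. We adopt this point of view. Choosing the deleted index with care, we place the completions in integral overlattices of $B$, and a variant of the argument of \cite{OAI} bounds their number crudely (Proposition \ref{count}). The new step is an amplification which removes the remaining factor. It rests on three observations.

\begin{itemize}
\item The expected number of integral overlattices of index $h$ is about $h^{-2}$.
\item Suppose that a lattice contains $K$ vectors which can serve as rows. Exchange two rows for two of these vectors which are parallel modulo the other rows and a prime $p\approx K$. A proportion $1/p$ of all exchanges are of this kind, but they produce an overlattice of index divisible by $p$, which has probability about $p^{-2}$. This gains a factor $K$. Two nested exchanges gain more, and dispose of every $K$ above a fixed power of $n$.
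\item If $K$ is polynomial and there are two completions, then for a suitable pair of rows the index after the exchange has a divisor larger than any prescribed power of $n$. Thus there is rarely more than one completion in a lattice.
\end{itemize}

The nested use of the pigeonhole principle is reminiscent of Zakharov's work on Heilbronn's problem \cite{Zak}. Our argument is different from the high-moment Fourier analysis of \cite{HSW}, which is carried out for independent rows.

As in \cite{FJ}, the argument reduces to a structural theorem proved with modular arithmetic. We need exact first moments, in the style of Wood \cite{Wood}, for arbitrary moduli as large as $e^{cn}$. We compare the symmetric matrix with a lazy block matrix, as in \cite{CJMS2,LYY}, and handle independent rows by the swapping method of \cite{KKS,TV}. Swapping gains a constant factor for each codimension. Over $\R$ this was shown by Hunter, Kwan, Sauermann and Sawhney \cite{HKSS}; we prove a version for lattices using entropy ideas from \cite{GMT,GGMT}. For larger primes we adapt the weighted count of \cite{LYY}, and keep a short list of candidate primes as in \cite{NW}.

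Section \ref{sec2} reduces Theorem \ref{main} to the structural theorem, Section \ref{sec3} proves that theorem, and Section \ref{sec4} concludes. The appendices contain the crude count and the entropy estimate.

\medskip\noindent\textbf{Notation.} The dimension is always sufficiently large, and we omit immaterial roundings. The letters $c,C$ denote positive constants which may change from line to line. Exponents in expressions $N^C$ are absolute unless stated otherwise. We write $A_{-T}$ for $A$ with the rows and columns in $T$ deleted, $\T=\R/\Z$, $\tau$ for the divisor function and $\varphi$ for Euler's function.

\section{Proof strategy: reduction to the structural theorem}\label{sec2}

\subsection{Preliminary reductions}

As in \cite{OAI}, we pass to bits. Multiplying $M_n$ by a sign and conjugating by a diagonal sign matrix makes its first row all ones. The Schur complement of the corner is then $-2M$, where $M$ is a uniform symmetric $0/1$ matrix of order $N=n-1$. Two rows of $M_n$ agree up to sign exactly when $M$ has a zero column or two equal columns. We then call $M$ \emph{trivial}. Until Section \ref{sec4}, the letter $n$ is free for other uses.

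Put $\Omega=2^{N(N-1)/2}$, so that there are $2^N\Omega$ matrices $M$. We must show that $O(\Omega)$ of them are singular and nontrivial. A set of size at most $e^{-cN}\Omega$ is called \emph{negligible}.

\begin{definition}
A \emph{bit matrix} is a random symmetric matrix $A$ of order $n\in[N-\sqrt N,N+1]$ with at most four \emph{special} indices. Entries with both indices special are fixed integers of size at most $N^C$. The other entries on and above the diagonal are independent uniform bits.
\end{definition}

\begin{lemma}\label{corank}
Over any field, a symmetric $n\times n$ matrix with independent entries on and above the diagonal, each uniform on two values, has corank at least $k$ with probability at most $2^{n-k^2/2}$.
\end{lemma}
\begin{proof}
Some nonsingular principal submatrix has order equal to the rank. Its rows determine the complementary principal block.
\end{proof}

Put $p^*=p$ for an odd prime $p$, and $2^*=4$.

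\begin{lemma}\label{sparse}
There is an absolute $\delta>0$ such that every bit matrix $A$ has the following properties.

\textup{(a)} Except with probability $0.4^N$, the following holds for every set $T$ of at most $\delta N$ rows containing the special ones. Suppose $Ay$ vanishes outside $T$, where either $y\ne0$ is real and has fewer than $\delta N$ coordinates of size at least $N^{-6}\|y\|_\infty$, or $y$ is a vector modulo some $p^*$, nonzero modulo $p$, with fewer than $\delta N$ nonzero coordinates. Then a column of $A$, or a difference of two columns, vanishes outside $T$. The probability that this conclusion holds for some $T$ is at most $e^{-cN}$.

\textup{(b)} Except with probability $e^{-cN}$, if $y$ has fewer than $\delta N$ nonzero coordinates over $\Q$ or $\F_p$ with $3\le p\le N$, and $Ay$ has at most four entries outside $\{0,1\}$, then $y\in\{0,e_1,\dots,e_n\}$.
\end{lemma}
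\begin{proof}
In (b), let $T$ consist of the special and the exceptional rows. Let $I$ be the set of fewer than $\delta N$ coordinates in the statement, and let $X$ be the submatrix with columns $I$ and rows outside $T$. Choose a set $R$ of at most $|I|$ rows of which every row of $X$ is a combination. The coefficients can be taken in $[-1,1]$ in the real case, by maximizing volume, and in $\Z_{(p)}$ in the modular case. There are $e^{O(\delta\log(1/\delta))N}$ choices of $T,I,R$. Fix them and expose $X_R$. The rows of $X$ outside $I\cup R$ remain independent.

In the real case let $\|y\|_\infty=1$. If the third largest coordinate is below $N^{-2}$, the two largest give the conclusion. Otherwise choose $y'$, depending only on $X_R$, with three coordinates of size at least $N^{-2}$ and $\|X_Ry'\|_\infty\le2N^{-5}$. Every row $x$ of $X$ satisfies $|x\cdot y'|\le2N^{-4}$. For a fresh row this has probability at most $3/8$, by Sperner's theorem.

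In the modular case we may assume that $X$ has full column rank over $\Q$, by the real case. Then $p\mid\det X_R$, which leaves at most $N^2$ primes. A unit multiple of $e_i$ or $e_i-e_j$ gives the conclusion. Otherwise choose a kernel vector $y'$ of $X_R$ not of this form, with a coordinate $y'_1=1$. A fresh row is orthogonal to it only if $\sum_{j>1}x_jy'_j\in\{0,-1\}$. This has probability at most $3/4$, and then $x_1$ is forced. So we again get $3/8$ for each row. This proves the first claim in (a) for small $\delta$, and the last claim is a union bound.

For (b), also fix the $0/1$ values of $X_Ry$, and choose $y'\notin\{0,e_1,\dots,e_n\}$ with these values. A fresh row has $x\cdot y'\in\{0,1\}$ with probability at most $3/4$.
\end{proof}

\begin{lemma}\label{divisors}
For each $\eta'>0$ there is $P_0$ such that, outside a negligible set, no prime power $d\ge P_0$ divides $\eta'N$ coordinates of the primitive kernel vector $v$ of a nontrivial $M$ of corank one.
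\end{lemma}
\begin{proof}
Suppose $d$ divides $v_i$ for all $i\in I$, where $|I|=\eta'N$. We may assume that $d$ is prime or $d\le P_0^2$. If $v_I=0$, we take $d\le 2P_0$. By Lemma \ref{sparse}(a), at least $\delta N$ coordinates of $v$ have order at least $P_0/2$ in $\Z/d$. The vector $v_{I^c}$ is in the kernel modulo $d$ of $X=M_{[N]\times I^c}$.

By Lemma \ref{corank}, we may assume that every principal submatrix has corank at most $N^{0.6}$ modulo every prime up to $N^N$. Hence, for some $R\subset I$ with $|R|\le2N^{0.6}$, the rows $I^c\cup R$ of $X$ have the same rational rank and the same kernel modulo $d$ as $X$. Expose these rows. They leave at most $N^2$ choices of $d$: if $d>P_0^2$, then $X$ has full column rank and $d$ divides all its maximal minors.

For each $d$, choose a kernel vector $y$ with $k=\delta N$ coordinates of order at least $P_0/2$. By Fourier inversion and H\"older's inequality, a fresh row is orthogonal to $y$ with probability at most $2/P_0+C/\sqrt k$. The total probability is at most $2^{N+o(N)}(3/P_0)^{\eta'N/2}$, which is below $4^{-N}$ for large $P_0$.
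\end{proof}

For a nonsingular symmetric integer matrix $A$,  the group $G_A=\Z^n/A\Z^n$ carries the pairing $x^TA^{-1}y\bmod\Z$. A class is \emph{isotropic} if it pairs trivially with itself, and a subgroup is isotropic if the pairing vanishes on it. Isotropic subgroups correspond to the \emph{integral overlattices} of $A$, namely the lattices $\cL\supset\Z^n$ on which the bilinear form $A$ is integral. Let $d_1(A),d_2(A),\dots$ be the invariant factors of $G_A$, with $d_{k+1}\mid d_k$, and put
\[w_A(x)=\prod_{k\ge3}\gcd\big(\operatorname{ord}(x),d_k(A)\big).\]
The next result is proved in Appendix \ref{appA}.

\begin{proposition}\label{count}
Given $C,\varepsilon>0$, there are $\eta>0$ and a class of \emph{typical} symmetric $0/1$ matrices of each order $m\in\{N-5,N-1\}$, of probability at least $1-8^{-N}$, with the following property. Let $A$ be a nonsingular symmetric integer matrix of order $N-1$ with entries of size at most $N^C$, whose leading $m\times m$ block is typical and nonsingular. Let $\cA$ be a set of isotropic vectors with the first $m$ coordinates in $\{0,1\}$ and the others of size at most $N^C$. If $w_A(x)\le N^{\eta N}$ and $|x^TA^{-1}x'|\le N^C$ for all $x,x'\in\cA$, then $|\cA|\le\tau(d_2(A))2^{\varepsilon N}$.
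\end{proposition}

\begin{theorem}[\cite{OAI}]\label{potential}
For a uniform symmetric $0/1$ matrix $B$ of order $N-1$,
\[\E\big[1_{\det B\neq0}\,2^{(7/5)\log_Nd_2(B)}\big]\le2^{o(N)}.\]
\end{theorem}
This is a weakening of the proposition ``Potential moment'' in \cite[Section 2]{OAI}, whose exponent $N\Psi(B)$ is at least $(7/5)\log_Nd_2(B)$. Treating the primes below $N^{1-o(1)}$ separately gives $\tau(d)\le2^{\log_Nd+o(N)}$ for $d\le N^N$. Hence
\begin{equation}\label{taumoment}
\E\big[1_{\det B\ne0}\,\tau(d_2(B))^{7/5}\big]\le2^{o(N)}.
\end{equation}

We now list the properties that the structural theorem supplies. Let $P=e^{c_0N}$, where $c_0$ is the absolute constant of Theorem \ref{struct}, and put $\Gamma_j(A)=\{\theta\in\T^n:A\theta=0,\ \theta_j=0\}$.

\begin{enumerate}
\item[(N1)] $A$ and every $A_{-j}$ are nonsingular, and every $\Gamma_j(A)$ has exponent less than $P$ and order at most $P^4$.
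\item[(N2)] $G_A$ has no cyclic isotropic subgroup of order in $[P,P^2]$.
\item[(N3)] Suppose $Au$ has at most four entries outside $\{0,1\}$. If $u=v/Q$ with integers $|v_i|,Q\le P^3$, or if $u\in\F_p^n$ with $3\le p\le N$ has fewer than $\delta N$ nonzero coordinates, then $u\in\{0,e_1,\dots,e_n\}$.
\item[(N4)$_\kappa$] $\tau(|\det A_{-j}|)\le e^{\kappa N}$ for every $j$.
\item[(N5)$_\xi$] $\|A^{-1}\|\le P$, and for each $t\le4$, all but $\xi N^t$ of the $t$-sets $T$ have $|\det A_{-T}|$ at least $N^{-250}$ times the absolute value of every minor of $A$ of order $n-t$.
\end{enumerate}

By Theorem \ref{struct}, a bit matrix fails (N1)--(N3) with probability at most $e^{-c_1N}$, with $c_1$ absolute. Each of the other properties fails with exponentially small probability, at a rate depending on $\kappa$ or $\xi$; for (N5) we assume that there are no special indices. We choose constants
\[\kappa_1,\ \kappa_0,\ \gamma,\ \xi,\ \varepsilon,\ \eta\]
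in this order, each sufficiently small in terms of the preceding ones and the absolute constants.

Let $M$ have corank one and primitive kernel vector $v$. If $v_i\neq0$, then $M_{-i}$ is nonsingular, and the deleted column $z$ is isotropic of order $|v_i|$. Let $\cI(M)$ be the set of $i$ with $|v_i|\ge N^{-6}\|v\|_\infty$ and $w_{M_{-i}}(z)\le N^{\eta N}$.

\begin{lemma}\label{reduce}
Outside a negligible set, every nontrivial singular $M$ has corank one, satisfies the conclusions of Lemma \ref{sparse}\textup{(a)}, and has the following properties. The matrices $M_{-T}$ with $|T|\in\{1,5\}$ are typical, $|\cI(M)|\ge\delta N/2$, and $M_{-i}$ satisfies \textup{(N1)--(N3)}, \textup{(N4)}$_{\kappa_0}$ and \textup{(N5)}$_\xi$ for every $i\in\cI(M)$.
\end{lemma}
\begin{proof}
First take $M$ of corank one, and discard the exceptions to typicality and to Lemmas \ref{sparse}(a) and \ref{divisors}, with $\eta'=\delta\eta/2$. Let $k(p^e)$ be the number of nonzero invariant factors of $M$ divisible by $p^e$. Then $\sum k(p^e)\log p\le\frac12N\log N$ by Hadamard's inequality. At most $k(p^e)+2$ invariant factors of $M_{-i}$ are divisible by $p^e$, since the kernel of $M_{-i}$ modulo $p^e$ is a cyclic extension of a subgroup of that of $M$. Therefore
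\[\log w_{M_{-i}}(z)\le\sum_{p^e\mid v_i}k(p^e)\log p.\]
The prime powers below $P_0$ contribute $O(N)$, and each of the others divides at most $\eta'N$ coordinates. By Markov's inequality, $w_{M_{-i}}(z)>N^{\eta N}$ for at most $\delta N/2$ indices. Lemma \ref{sparse}(a) now gives $|\cI(M)|\ge\delta N/2$.

Given $i$ and a typical $B=M_{-i}$, Proposition \ref{count} allows at most $\tau(d_2(B))2^{\varepsilon N}$ matrices $M$ with $i\in\cI(M)$. By \eqref{taumoment} and H\"older's inequality, the $B$ failing one of the listed properties account for a negligible set.

The remaining $M$ have no zero coordinate in $v$. Indeed, if $v_j=0$ and $i\in\cI(M)$, then $u=M_{-i}^{-1}z$ reduces to an element of $\Gamma_j(M_{-i})$. So (N1) and (N3) would make $M$ trivial.

Finally, suppose $M$ has corank $k\ge2$. By Lemma \ref{corank} we may assume $k\le N^{0.6}$. Following \cite{OAI}, flip the diagonal entries at $k-1$ coordinates that are independent as functionals on $\ker M$. Pairing with $\ker M$ shows that the new kernel consists of the old kernel vectors that vanish at these coordinates. The new matrix is nontrivial, has corank one, and has a zero coordinate in its kernel vector. It therefore lies in a negligible set, and it has $2^{o(N)}$ preimages.
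\end{proof}

\subsection{Exchanging rows}

Let $\cM$ be the set of matrices retained in Lemma \ref{reduce}. A matrix $M\in\cM$ defines a nondegenerate integral form $\ip{\cdot,\cdot}$ on $\Z^N/\Z v$, and is the Gram matrix of the images $x_1,\dots,x_N$ of the standard basis.

Call a prime \emph{rough} if it is at least $P$, and \emph{smooth} otherwise. Under (N1), $G_A$ is cyclic at rough primes, and the isotropic elements of a cyclic group form an isotropic subgroup. Applying this to $M_{-i}$, we see that $\Z^N/\Z v$ has a largest integral overlattice whose index has only rough prime factors. Call it $\cL(M)$.

Suppose that $N-1$ vectors of $\cL(M)$ have a Gram matrix $A$ satisfying (N1) and (N2). Then $\cL(M)$ is determined by $A$ and its \emph{smooth part}, the component of $\cL(M)/\Z^{N-1}$ at smooth primes. By (N2), this part has exponent less than $P$. We also view it as an overlattice of $A$.

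A five-element set $J\subset\cI(M)$ is \emph{regular} if, whenever $i\in T\subset J$, the set $T\setminus\{i\}$ satisfies the inequality in (N5) for $M_{-i}$. All but $C\xi N^5$ five-element subsets of $\cI(M)$ are regular. Fix $J$, and let $\cM_J$ consist of the $M\in\cM$ for which it is regular.

For $M\in\cM_J$, call the $x_l$ with $l\notin J$ the \emph{core}. Its Gram matrix $B=M_{-J}$ is nonsingular. Let $S$ be the $5\times5$ Schur complement of $B$ in $M$, and let $S^a$ be the Schur complement of $S_{aa}$ in $S$. By Cramer's rule and regularity,
\begin{equation}\label{pivots}
\|B^{-1}M_{J^c\times\{a\}}\|_\infty\le N^C,\qquad|S_{cd}|\le N^C|S_{aa}|,\qquad|S^a_{cd}|\le N^C|S^a_{bb}|\quad(b\neq a).
\end{equation}
In each comparison, the two minors involved omit a common index of $J$.

Let $V$ be the four-dimensional orthogonal complement of the core, and write $\bar y$ for the projection of $y$ to $V$. The \emph{frame} of $M$ is the Euclidean norm on $V$ given by $\|\sum t_a\bar x_a\|^2=t^T|S|t$, where $|S|=(S^2)^{1/2}$. It is self-dual, meaning that $\|y\|=\max_{\|y'\|=1}\ip{y,y'}$. By \eqref{pivots} we have $\|\bar x_a\|\le N^C$. Using $t^T|S|t\le\|t\|\,\|St\|$, we also get
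\begin{equation}\label{nonnull}
\|y\|^2\le N^C|\ip{y,y}|\qquad\text{for }y=\bar x_a\text{ and for }y=\bar x_b-(S_{ab}/S_{aa})\bar x_a.
\end{equation}
The distance between two norms is the maximum absolute logarithm of their ratio.

Call two triples (core, lattice, frame) \emph{close} if some isometry of the lattices, matching the core vectors in order, brings the frames within distance $1$. Among the triples arising from $\cM_J$, with lattice $\cL(M)$, choose a maximal family with no two close. Call its members \emph{objects}. Assign each $M\in\cM_J$ to a close object $O$, and fix an isometry. The five vectors $(x_a)_{a\in J}$ then become an \emph{edge} of $O$, and each of them is a \emph{vertex}. An edge determines $M$. We write $|O|$ for the number of edges.

A vector $y$ in the lattice of $O$ is \emph{admissible} if it is neither zero nor a core vector, its inner products with the core form a $0/1$ vector $y^\circ$, and $\|B^{-1}y^\circ\|_\infty,\|\bar y\|\le N^{C_*}$. Here $C_*$ is a large absolute constant. Vertices are admissible, and inner products between admissible vectors are integers of size at most $N^C$.

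A \emph{tuple} of $O$ consists of distinct admissible vectors $z_1,\dots,z_4$ such that $z_1$ and $z_3$ lie in a common edge. Its \emph{matrix} is the Gram matrix of the core and the tuple. This is a value of a bit matrix of order $N-1$, with one of $N^C$ possible special blocks.

\begin{lemma}\label{frames}
For each nonsingular $A$ there is a list of $N^C$ norms such that, whenever $A$ is the matrix of a tuple of $O$, the frame of $O$ is within distance $1/2$ of a listed norm. If $A$ satisfies \textup{(N1)} and \textup{(N2)}, then at most $N^C$ pairs consisting of an object and a tuple have matrix $A$ and a given smooth part.
\end{lemma}
\begin{proof}
The matrix $A$ determines $V$, its form, and the vectors $\bar z_i$. Let $\Pi$ be the span of $\bar z_1$ and $\bar z_3$. By \eqref{nonnull}, $\Pi$ has an orthogonal basis $y_1,y_2$, determined by $A$, with $\ip{y_i,y_i}=\pm1$ and $\|y_i\|\le N^C$. So the orthogonal projection to $\Pi$ has norm at most $N^C$. Up to distance $O(\log N)$, the frame is thus the sum of the norm on $\Pi$ in which $y_1,y_2$ are orthonormal and a self-dual norm on the plane $\Pi^\perp$.

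If the form on $\Pi^\perp$ is definite, there is only one self-dual norm. Otherwise write the form as $2\ell_1\ell_2$. The self-dual norms are then $(e^{2t}\ell_1^2+e^{-2t}\ell_2^2)^{1/2}$ with $t\in\R$. The projections of $\bar z_2,\bar z_4$ to $\Pi^\perp$ have norm at most $N^C$. Their Gram determinant is a ratio of nonzero minors of $A$, so it has size at least $N^{-O(N)}$. This confines $t$ to an interval of length $O(N\log N)$. A ball of radius $O(\log N)$ in the space of norms is covered by $N^C$ balls of radius $1/2$, which proves the first claim.

Given the smooth part, the lattice is determined, and each listed norm is near at most one object. Within that object, the tuple is determined by $A$ and its inner products with a fixed edge.
\end{proof}

Call $O$ \emph{clean} if the matrix of each of its tuples satisfies (N1) and (N2).

\begin{lemma}\label{clean}
Every object has at most $e^{2\kappa_0N}$ vertices. The matrices assigned to objects that are not clean form a negligible set.
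\end{lemma}
\begin{proof}
Let $A$ be the nonsingular matrix of a tuple. Suppose $A_{-j}=A'_{-j}$, where $A'$ satisfies (N1) and (N4)$_\kappa$, with $\kappa\in\{\kappa_0,\kappa_1\}$. In the chain
\[\{\theta:A\theta=0\}\supset\Gamma_j(A)\supset\Gamma_j(A)\cap\Gamma_j(A')\]
the first group is isomorphic to $G_A$, and both quotients are cyclic. Also, $\Gamma_j(A)$ embeds in the kernel of $A_{-j}$ on the torus. Hence $d_2(A)\mid\det A'_{-j}$ and $\prod_{k\ge3}d_k(A)\le P^4$. By Proposition \ref{count}, the objects near any one norm listed in Lemma \ref{frames} have at most $e^{\kappa N}2^{\varepsilon N}$ vertices in all, when vertices are written in the coordinates of $A$. Taking $A=A'$ from an edge proves the first claim. It also follows that
\begin{equation}\label{indegree}
\text{at most $e^{6\kappa N}$ matrices are assigned to objects having a tuple with matrix $A$.}
\end{equation}

Take a tuple, and an edge containing $z_1,z_3$ and two further vertices $x,x'$. The matrix $A_0$ of the core and $z_1,z_3,x,x'$ has all the properties in Lemma \ref{reduce}. If $z_2$ were in the span of the core and $z_1,z_3$, its coordinates with respect to $A_0$ would have common denominator less than $P$ by (N1), and size at most $N^CP$ by (N5). This contradicts (N3). So replacing one of $x,x'$ by $z_2$ gives a nonsingular matrix $A_1$. The same holds for $z_4$.

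By \eqref{indegree} with $\kappa_0$, we may discard all objects in which such an $A_1$ fails (N1)--(N3) or (N4)$_{\kappa_1}$. They account for a negligible set because $\kappa_0$ is small in terms of $\kappa_1$.

Now suppose that the core and $z_1,\dots,z_4$ satisfy a primitive integer relation. The coefficients of $z_2$ and $z_4$ are both nonzero. They have size less than $P$, by (N1) for the matrices $A_1$ formed with $z_4$ and with $z_2$ respectively. By (N5) for $A_0$, all coefficients have size at most $P^3$. This contradicts (N3) for $A_1$.

The matrix of the tuple is therefore nonsingular, and it differs from $A_1$ in one row and column. By \eqref{indegree} with $\kappa_1$, its failures of (N1) and (N2) also account for a negligible set.
\end{proof}

\subsection{Bounding the rich objects}

Let $a_k(h)$ be the number of overlattices of $\Z^k$ of index $h$. Hermite normal form gives $a_k(h)\le Ch^k/\varphi(h)$. We use the following estimate from Theorem \ref{struct}(iii). If $\mathfrak F$ is a family of overlattices $\cL\supset\Z^n$ whose quotients have at most five generators and exponent at most $P^2$, then
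\begin{equation}\label{FM}
\sum_{\cL\in\mathfrak F}\Pr[A\text{ is integral on }\cL]\le\sum_{\cL\in\mathfrak F}[\cL:\Z^n]^{-(n+1)}+e^{-c_1N}.
\end{equation}
The smooth part of a tuple is generated by the five vertices of an edge, so \eqref{FM} applies to it.

Let $\alpha$ be a large absolute constant, and call $O$ \emph{rich} if $|O|\ge N^{20\alpha+10}$.

\begin{proposition}\label{rich}
Over all $J$, at most $\Omega$ matrices are assigned to clean rich objects.
\end{proposition}
\begin{proof}
Fix a prime $p_1\in[N^\alpha,2N^\alpha]$ and one prime in each dyadic interval. Let $O$ be clean and rich.

At most $|O|^{1/5}/2$ vertices have degree at least $10|O|^{4/5}$, so at least half of the edges contain a vertex of smaller degree. Dyadic decomposition gives $\Delta\le10|O|^{4/5}$ and a set of $K_1\ge|O|/(CN\Delta)$ vertices of degree at least $\Delta$. Each of them shares an edge with at least $K_2=\max\{4,(\Delta/5)^{1/4}\}$ other vertices. We have $K_1\ge4p_1^3$ and $K_2\le CNK_1$, so
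\begin{equation}\label{edges}
|O|\le CNK_1K_2^4\le CN^2K_1^2K_2^3.
\end{equation}

Let $\cL$ be the lattice of $O$. Its quotient by the saturation of the core is $\Z^4$, and $\F_{p_1}^4$ is covered by $2p_1^3$ lines. By Cauchy--Schwarz, at least $K_1^2/(4p_1^3)$ pairs $z_1\neq z_2$ from our set lie on a common line modulo $p_1$.

For each such pair, let $\cL_2$ be the saturation of the lattice generated by the core and $z_1,z_2$. Cleanliness gives $\cL/\cL_2\cong\Z^2$. If $K_2\ge100$, take a prime $p_2\in[K_2/20,K_2/5]$ from the fixed list; otherwise put $p_2=1$. Among the neighbours of $z_1$ other than $z_2$, at least $cK_2^2/p_2$ pairs $z_3\ne z_4$ lie on a common line in $\cL/\cL_2$ modulo $p_2$.

For each resulting tuple, $p_1$ divides the index $h_1$ of the lattice generated by the core and $z_1,z_2$ in $\cL_2$. Likewise $p_2$ divides the index $h_2$ of $\Z z_3+\Z z_4$ in $\cL/\cL_2$. Both primes are smooth, since $p_2\le e^{2\kappa_0N}$, so the same divisibilities hold for the smooth part. By \eqref{edges}, the number of these tuples is at least $c|O|/(N^2p_1^3p_2^2)$.

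With $n=N-1$, there are $a_{n-2}(h_1)a_2(h_2)h_2^{n-2}$ overlattices of $\Z^n$ with given indices $h_1,h_2$. Indeed, one chooses $\cL_2$, the projection to the last two coordinates, and a homomorphism from a group of order $h_2$ to the torus $\R^{n-2}/\cL_2$. The sum on the right of \eqref{FM} is therefore at most
\[C\sum_{p_1\mid h_1}\frac1{h_1^3\varphi(h_1)}\sum_{p_2\mid h_2}\frac1{h_2\varphi(h_2)}\le\frac C{p_1^4p_2^2}.\]
By Lemma \ref{frames}, the total number of such tuples in all clean objects, for given $p_2$, is at most $N^C\Omega(p_1^{-4}p_2^{-2}+e^{-c_1N})$. Summing over $p_2$ and $J$ gives
\[\sum|O|\le N^C\Omega\big(p_1^{-1}+p_1^3e^{4\kappa_0N-c_1N}\big).\]
The exponent $C$ does not depend on $\alpha$, so this is at most $\Omega$ for large $\alpha$.
\end{proof}

\subsection{Bounding the remaining matrices}

Let $\cM'$ consist of the $M\in\cM$ that are assigned to a clean object which is not rich, for every regular $J$.

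Let $u$ be a large absolute integer, and let $q$ be the product of the primes in $[N^{1/10},N^{1/5}]$. Two elements of $(\Z/q)^2$ are \emph{linked} if they are linearly dependent modulo at least $u$ of these primes.

\begin{lemma}\label{linked}
Given $L,\delta',u$, there is $\gamma>0$ such that $\delta'N$ independent uniform elements of $(\Z/q)^2$ have fewer than $\gamma N^2$ linked pairs with probability at most $e^{-LN}$.
\end{lemma}
\begin{proof}
Put $k=\delta'N$ and expose the first half. We may assume it has fewer than $\gamma N^2$ linked pairs. For each exposed element and each $p\mid q$, fix a line modulo $p$ containing it.

A new element lies on at least $u$ of the lines of a given element with probability $\lambda\ge c(u)$, and is then linked to it. Two unlinked elements share fewer than $u$ lines, and membership in two distinct lines is independent. The corresponding events therefore have covariance $O(uN^{-1/10})$. By Chebyshev's inequality, a new element is linked to fewer than $\lambda k/4$ exposed ones with probability at most $\pi=C\gamma/(\lambda\delta')^2+o(1)$.

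For small $\gamma$, this must happen for half of the new elements. That has probability at most $2^k\pi^{k/4}\le e^{-LN}$.
\end{proof}

\begin{proposition}\label{poor}
$|\cM'|=O(\Omega)$.
\end{proposition}
\begin{proof}
Call $i_0\in\cI(M)$ \emph{usable} if, for all but $\gamma N^2/2$ pairs $i,j\in\cI(M)$, some regular set contains $i_0,i,j$. Since $\xi$ is small in terms of $\gamma$, every $M$ has at least $\delta N/4$ usable indices. It therefore suffices to fix $i_0$ and show that it is usable for $O(\Omega)$ matrices in $\cM'$.

Specify these matrices by $B_0=M_{-i_0}$ and the deleted column $z$. Group them according to $B_0$ and the smooth part, which is the cyclic subgroup generated by the smooth component of $z$. By \eqref{FM} and $\sum_h1/(h\varphi(h))<\infty$, there are $O(\Omega)$ groups. Since $s\le1+s(s-1)$, it remains to show that there are $O(\Omega)$ pairs of distinct matrices $M=(B_0,z)$ and $M'=(B_0,z')$ in the same group.

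Such a pair has $\cL(M)=\cL(M')$, so we may regard $z'$ as a vector of $\cL(M)$. The Gram matrix $M^+$ of $x_1,\dots,x_N,z'$ has corank two. It is a value of a bit matrix of order $N+1$, with special indices for $z$ and $z'$. Reduce a basis of its integer kernel modulo $q$, obtaining $W\in((\Z/q)^2)^{N+1}$.

We claim that, for $p\mid q$, every nonzero vector $y$ in the reduction of this kernel modulo $p$ has at least $\delta N/4$ nonzero coordinates. Suppose not. If its $z'$-coordinate is zero, this contradicts Lemma \ref{sparse}(a) for $M$. Otherwise choose $i\in\cI(M)\setminus\{i_0\}$ outside its support, and apply (N3) to $M_{-i}$. It follows that the column $z'$ is zero, a column of $B_0$, or $z$. Each of these is impossible.

Suppose that $W$ has fewer than $\gamma N^2$ linked pairs in $\cI(M)\setminus\{i_0\}$. A random choice gives a set $J'$ of $\lfloor(N+1)/2\rfloor$ nonspecial indices which contains $\delta N/16$ elements of $\cI(M)$, and on which each of the $e^{o(N)}$ nonzero characters of $(\Z/q)^2$ takes at least $\delta N/16$ nonzero values on $W$. By Lemma \ref{linked} and a union bound over subsets, $W_{J'}$ lies in a fixed set of density at most $2^Ne^{-LN}$, where $L$ is as large as we wish. Theorem \ref{struct}(iv) bounds the number of these $M^+$ by $N^C8^Ne^{-10N}\Omega$, which is negligible.

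In every other case, there is a linked pair $i,j$ and a regular set $J=\{i_0,i,j,c,d\}$. The vector $z'$ has coordinates of size at most $N^6$ with respect to $B_0$, so it is admissible for the object of $M$. Hence $(x_{i_0},x_d,x_c,z')$ is a tuple.

For each prime $p$ linking $i$ and $j$, some kernel vector that is nonzero modulo $p$ has its $i$th and $j$th coordinates divisible by $p$. Thus the core and this tuple are dependent in $\cL(M)/p\cL(M)$. The smooth part of the tuple therefore has order at least $N^{u/10}$.

By Lemma \ref{frames} and \eqref{FM}, there are at most $N^{C-u/20}\Omega$ choices for $J$, the object and the tuple. The pair $M,M'$ is then determined by an edge, for which there are fewer than $N^{20\alpha+10}$ choices. Taking $u$ large completes the proof.
\end{proof}

\section{The structural theorem}\label{sec3}

\subsection{Statement and initial reductions}

For a finite abelian group $G$, call a vector over $G$ \emph{$\delta'$-dense} if every nonzero character of $G$ is nonzero on at least $\delta'N$ of its coordinates.

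\begin{theorem}\label{struct}
There are absolute constants $c_0,c_1>0$ such that, with $P=e^{c_0N}$, every bit matrix $A$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] \textup{(N1)--(N3)} hold except with probability $e^{-c_1N}$.
\item[\textup{(ii)}] \textup{(N4)}$_\kappa$ holds except with probability $e^{-c(\kappa)N}$. If there are no special indices, \textup{(N5)}$_\xi$ holds except with probability $e^{-c(\xi)N}$.
\item[\textup{(iii)}] The estimate \eqref{FM} holds.
\item[\textup{(iv)}] For each $\delta'>0$ there are $L,c'>0$ as follows. Let $G$ have at most two generators and order at most $e^{c'N}$, and let $J$ be a set of $\lfloor n/2\rfloor$ nonspecial indices. Let $\Theta\subset G^J$ consist of $\delta'$-dense vectors and have density at most $e^{-LN}$. Then
\[\sum_{w\in G^n:\,w_J\in\Theta}\max_b\Pr[Aw=b]\le e^{-10N}.\]
\end{enumerate}
\end{theorem}

We deduce (i)--(iii) from (iv) and the next three propositions. All four statements are proved in Section \ref{proofs}.

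\begin{proposition}\label{EQ}
There is $c>0$ such that, if $G$ has at most five generators, $|G|\le e^{cN}$, and $U$ is a uniform symmetric matrix modulo $|G|$, then
\[\sum_{w\in G^n}\max_b\big|\Pr[Aw=b]-\Pr[Uw=b]\big|\le e^{-cN}.\]
\end{proposition}

\begin{proposition}\label{HP}
For every $c_0>0$ there is $c>0$ such that, except with probability $e^{-cN}$, either $A$ is singular or the following holds. For every prime $p\ge P$ dividing $\det A$, each translate of the column space of $A$ modulo $p$ contains at most $e^{-cN}2^n$ points of $\{0,1\}^n$.
\end{proposition}

\begin{proposition}\label{diag}
Let $\xi>0$ and suppose there are no special indices. Except with probability $e^{-c(\xi)N}$, either $A$ is singular, or all but $\xi N$ diagonal entries of $A^{-1}$ have size at least $N^{-60}$ times that of its largest entry.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{struct}\textup{(i)--(iii)}]
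Choose $c_0$ so small that all groups below are in the permitted range, and that the error in Proposition \ref{EQ} is at most $P^{-10}$.

For (iii), write $\cL=\Z^n+\sum_{a\le5}\Z w_a/q$, where $q$ is the exponent of the quotient. Integrality means that $Aw_a\equiv0\pmod q$ and $w_a^TAw_b\equiv0\pmod{q^2}$. This restricts $(Aw_a)_a$ modulo $q^2$ to at most $q^{5n}$ values. The same holds for each of the $q^{5n}$ lifts of $(w_a)_a$ from modulus $q$ to modulus $q^2$. Average over the lifts and apply Proposition \ref{EQ} with $G=(\Z/q^2)^5$. This lets us replace $A$ by $U$, with total error $P^{-8}$. In a Smith basis, the probability that $U$ is integral on $\cL$ is seen to be $[\cL:\Z^n]^{-(n+1)}$. This proves (iii), and summing over $h\ge P$ gives (N2).

For $w\in(\Z/q)^n$ of order $h$ we have $\Pr[Uw=0]=h^{-n}$. So for $q\le P^2$, Proposition \ref{EQ} has three consequences.
\begin{itemize}
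\item A kernel vector of order $q$ exists with probability at most $2/\varphi(q)$.
\item Such a vector with $w_j=0$ exists with probability at most $2/(q\varphi(q))$.
\item The kernel modulo $q$ has expected size at most $\tau(q)+1$.
\end{itemize}
The first, with $q$ prime, shows that $A$ is nonsingular except with exponentially small probability. The second excludes elements of $\Gamma_j$ of order in $[P,P^2]$. The third shows that $\Gamma_j$ has order at most $P^4$ once its exponent is below $P$.

For (N1) it remains to exclude elements of $\Gamma_j$ of prime order $p\ge P$. Put $j$ last and the other special indices first. Let $k_t$ be the corank modulo $p$ of the leading block $A_t$. We may assume that $A_t$ is nonsingular and satisfies Proposition \ref{HP} for all $t\ge n-\log^2N$. Then $k_t\le C\log N$, and at most $N$ rough primes divide $\det A_t$.

If $k_{n-1}=1$, the last column lies in the column space of $A_{n-1}$ modulo $p$. Otherwise $k_{n-1}\ge2$. Going backwards, the corank increases at each step until we meet a column that lies in the column space of the preceding block. This happens within $C\log N$ steps, at a block with $k_t\ge1$. Proposition \ref{HP} and a union bound over $t$ and $p$ complete (N1). The fixed entries in the last column cost at most a factor $8$.

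The sparse cases of (N3) are Lemma \ref{sparse}(b). For $v$ with at least $\delta N$ nonzero coordinates, take a prime $q\approx3e^{3L}P^3$. Choose $J$ so that $v_J$ is $(\delta/4)$-dense modulo $q$. The box containing $v_J$ has density at most $e^{-LN}$. There are at most $4^nn^4q^4P^3$ choices of $J$, $Q$ and $Av\bmod q$, so (iv) applies.

For (N4), suppose $\tau(|\det A_{-j}|)>e^{\kappa N}$. Primes below $\sqrt N$ contribute $e^{o(N)}$ to $\tau$, and there are at most $3N$ other prime factors counted with multiplicity. So there are at least $c(\kappa)N$ distinct prime factors, and half of them are at most $N^{C(\kappa)}$. The product $q$ of $s=c_0N/(C(\kappa)\log N)$ of these is at most $P$. The probability of this event is at most $\sum_q2/\varphi(q)\le2(C\log\log N)^s/s!\le e^{-c(\kappa)N}$.

For (N5), the main theorem of \cite{CJMS3} says that a random symmetric sign matrix of order $k$ has least singular value at most $tk^{-1/2}$ with probability at most $Ct+e^{-ck}$. Our reduction to bits identifies $-\frac12A^{-1}$ with a block of the inverse of such a matrix. This bounds $\|A^{-1}\|$.

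Next apply Proposition \ref{diag}, with $\xi/4$, to all $A_{-T}$ with $|T|\le3$. For all but $\xi N^t$ sets $T$, deleting the indices of $T$ one at a time uses pivots $\beta_1,\dots,\beta_t$, each at least $N^{-60}$ times the largest entry of the current inverse. The $s$th singular value of $A^{-1}$ is then at most $N^{61}|\beta_s|$, up to a constant. So every $t\times t$ minor of $A^{-1}$ has size at most $N^{250}|\beta_1\cdots\beta_t|$. Jacobi's identity for complementary minors gives (N5).
\end{proof}

\subsection{Tools and auxiliary results}

In this subsection $N/3\le m\le N$. For $0<s\le1/2$, let $\nu_s$ be the measure on $\Z^m$ whose coordinates are independent and equal $1$ or $-1$ with probability $s/4$ each, and $0$ otherwise. Its Fourier transform is $f_s(\theta)=\prod_j(1-s\sin^2\pi\theta_j)$. With $\cE(\theta)=\sum_j\sin^2\pi\theta_j$, we have
\[e^{-2s\cE}\le f_s\le e^{-s\cE},\qquad f_{s/2}\ge e^{s\cE/2}f_s,\qquad\prod_j|\cos\pi\theta_j|\le f_{1/2}(\theta).\]

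For a finite subgroup $\Gamma\subset\T^m$, put $\sigma_s(\Gamma)=\sum_{\theta\in\Gamma}f_s(\theta)$, so that $\nu_s(\Gamma^\perp)=\sigma_s(\Gamma)/|\Gamma|$. Let $E=E_s(\Gamma)$ be the mean of $\cE$ under the probability measure $f_s/\sigma_s$ on $\Gamma$. Jensen's inequality gives
\begin{equation}\label{gain}
\nu_s(\Gamma^\perp)\le e^{-sE/2}\nu_{s/2}(\Gamma^\perp).
\end{equation}

We need two lower bounds for $E$. The first is elementary and in the spirit of Hal\'asz \cite{Hal}:
\begin{equation}\label{shift}
\text{if $\theta\in\Gamma$ has $\cE(\theta)\le t\le\cE(k\theta)$ for some $k$, and $st\le1$, then $E\ge ct$.}
\end{equation}
Indeed, $\sqrt\cE$ is subadditive, so some multiple $\theta_1$ of $\theta$ has $t\le\cE(\theta_1)\le4t$. Translation by $\theta_1$ maps $\{\cE\le t/4\}$ into $\{t/4\le\cE\le7t\}$, where $f_s\ge e^{-14}$. To apply \eqref{shift}, note that the average of $\cE$ over the multiples of $\theta$ is half the number of nonzero coordinates of $\theta$.

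The second bound is proved in Appendix \ref{appB}.

\begin{lemma}\label{entropy}
If $p$ is prime and $\Gamma_0$ is a subgroup with $p\Gamma\subset\Gamma_0\subset\Gamma$, then $\sigma_s(\Gamma)\le p^{CE}\sigma_s(\Gamma_0)$, where $C$ is absolute.
\end{lemma}

\begin{corollary}\label{odl}
If $L'\subset L$ have finite index in $\Z^m$ and $L/L'\cong\F_p^j$, then $\nu_s(L')\le e^{-csj}\nu_{s/2}(L)$.
\end{corollary}
\begin{proof}
Let $\Gamma$ and $\Gamma_0$ be the annihilators of $L'$ and $L$. If $E\le j/(2C)$, then Lemma \ref{entropy} gives $\nu_s(L')\le p^{-j/2}\nu_s(L)$. Otherwise use \eqref{gain}.
\end{proof}

For $w\in G^m$, let $\ip w$ be the subgroup generated by its coordinates, and put $\Gamma_w=\{\chi(w):\chi\in\widehat G\}\subset\T^m$. Write
\[\rho_s(w)=\nu_s\{x:x\cdot w=0\}=\sigma_s(\Gamma_w)/|\ip w|,\qquad g(w)=\log\big(\rho_{s/2}(w)/\rho_s(w)\big).\]

\begin{lemma}\label{moments}
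Let $G$ have at most ten generators and order at most $e^{cm}$. Here $c$ and $C$ depend only on the parameters $s$, or $\delta'$ and $K$, in the relevant statement.
\begin{enumerate}
\item[\textup{(a)}] For $0\le g_0\le1$, we have $\sum_{g(w)\ge g_0}\rho_s(w)^m\le C|G|^Ce^{-g_0m/2}$.
\item[\textup{(b)}] $\sum_w\big(\rho_{1/2}(w)^m-|\ip w|^{-m}\big)\le e^{-cm}$.
\item[\textup{(c)}] If $\Theta\subset G^m$ consists of $\delta'$-dense vectors, then $\sum_{w\in\Theta}\rho_{1/2}(w)^m\le2^m|\Theta|/|G|^m+e^{-Km}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $w$, and let $L=\{x:x\cdot w=0\}$. Draw $m_1=\lceil m/2\rceil$ independent rows from $\nu_{s/2}$, followed by $m-m_1$ from $\nu_s$, all conditioned to lie in $L$.

Fix a prime $p$. After $i$ rows, their span in $L/pL$ has codimension at least $m-i$. By Corollary \ref{odl}, the next row lies in this span with probability at most $|G|e^{-cs(m-i)}$ in the first stage, since $\nu_{s/2}(L)\ge1/|G|$. In the second stage the probability is at most $e^{g(w)-cs(m-i)}$. So the final codimension $k_p$ has mean at most $C(g(w)+1)$.

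At most $|G|^{10}\prod_p|G_p|^{k_p}$ vectors of $G^m$ are orthogonal to all the rows, where $G_p$ is the $p$-part of $G$. By Markov's inequality applied to the logarithm, this number is at most $|G|^{C(g(w)+1)}$ with probability at least $1/2$. Remove the conditioning and sum over $w$. This gives
\[\sum_{g(w)\le t}\rho_{s/2}(w)^{m_1}\rho_s(w)^{m-m_1}\le2|G|^{C(t+1)}.\]
Now sum over the intervals $g_0+k\le g(w)\le g_0+k+1$.

(b) Put $s=1/2$ and $\sigma=\sigma_s(\Gamma_w)$. By (a), we need only consider $g(w)\le g_0$, for a small absolute $g_0$. Then $E\le4g_0$ by \eqref{gain}. By \eqref{shift}, all nonzero $\theta\in\Gamma_w$ have $\cE(\theta)>1/2$. So $E\ge(1-1/\sigma)/2$, and $\sigma\le1.01$.

The group $G$ has at most $|G|^{10}$ subgroups. For small fixed $c_2$, the terms with $\sigma\le1+e^{-c_2m}$ therefore contribute at most $2m|G|^{10}e^{-c_2m}$. Each other $w$ has a nonzero character $\chi$ of $H=\ip w$ with $\cE(\chi(w))\le4c_2m$. For given $H$ and $\chi$, this holds for at most $(0.7|H|)^m$ vectors, because $\sin^2\pi\chi\ge1/2$ on at least a third of $H$. These terms contribute at most $|G|^{11}(0.707)^m$.

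(c) Dense vectors generate $G$, so those with $\sigma_{1/2}(\Gamma_w)\le2$ give the first term. Take any other $w\in\Theta$, and a large constant $t_0$. If all nonzero elements of $\Gamma_w$ have $\cE>t_0$, then $E_{1/2}\ge t_0/2$. Otherwise \eqref{shift} gives $E_s\ge c/s$ for every fixed $s\le1/t_0$. In both cases, repeated use of \eqref{gain} gives $\rho_{1/2}(w)\le e^{-2K}\rho_{s'}(w)$ for some $s'=s'(K)$. Apply (a) with $s'$.
\end{proof}

A family of integer vectors \emph{certifies} a pair $(p,V)$, where $p\ge P$ is prime and $V$ is a subspace over $\F_p$, if it spans $V^\perp$ modulo $p$ and has larger rank over $\Q$ than over $\F_p$. Such a $p$ divides every nonzero minor of maximal order. So a family with entries of size at most $N^C$ certifies at most $N/2$ pairs.

\begin{lemma}\label{iidlarge}
Let $Z$ have $m+1$ independent rows with law $\nu_{1/2}$. For some $c_2=c_2(c_0)>0$ and every $k\ge1$, the probability that $Z$ has rank at most $m-k$ modulo some prime $p\ge P$ is at most $e^{-c_2km}$.
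\end{lemma}
\begin{proof}
To include rank deficiency over $\Q$, fix one prime $p_\infty>m^m$, and waive the condition on the rational rank for this prime. A family now certifies at most $N$ pairs. It suffices to bound the probability that the rows certify some $(p,V)$ with $\dim V=k$. Let $L\subset\Z^m$ be the preimage of $V^\perp$. Fix a small $\delta_1$, and then a much smaller $\varepsilon_1$.

Suppose first that $\nu_{1/2}(L)\le e^{-\varepsilon_1m}$. Some $m-k+1$ rows already certify the pair, and the other $k$ rows lie in $L$. This has probability at most $(m+1)^kNe^{-\varepsilon_1km}$.

Otherwise $\nu_{1/2}(L)\ge p^{-k/2}$. Lemma \ref{entropy} with $\Gamma_0=0$, together with \eqref{gain}, gives $\nu_{1/2}(L)\le e^{-ck}\nu_{1/4}(L)$, with $c$ absolute. Put $h=\delta_1m$, and draw $m+1-h$ auxiliary rows from $\nu_{1/4}$ conditioned on $L$. A subspace of codimension $j$ has $\nu_{1/4}$-measure at most $(7/8)^j$. So these rows are independent modulo $p$ with probability at least $1/2$. In that case, if $Z$ certifies $(p,V)$, so do the auxiliary rows together with some $h$ rows of $Z$. Hence
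\[\Pr[Z\text{ certifies }(p,V)]\le2\binom{m+1}he^{-ck(m+1-h)}\Pr[Z'\text{ certifies }(p,V)],\]
where $Z'$ has $h$ rows with law $\nu_{1/2}$ and the others with law $\nu_{1/4}$. The last probabilities sum to at most $N$.
\end{proof}

\subsection{Proofs of the propositions}\label{proofs}

Put $\nu=\nu_{1/2}$. Given disjoint sets $I,J$ of size $m$, with $J$ free of special indices, let $Z$ be an $I\times J$ matrix with independent rows of law $\nu$.

For $w\in G^n$ and $\theta\in\widehat G^n$, put $Y_{ii}=\theta_i(w_i)$ and $Y_{ij}=\theta_i(w_j)+\theta_j(w_i)$ for $i\ne j$. Fourier inversion gives
\begin{equation}\label{fourier}
\Pr[Aw=b]=|G|^{-n}\sum_\theta e^{-2\pi i\,\theta(b)}\widehat A(Y),\qquad|\widehat A(Y)|\le f_{1/2}(Y_{I\times J}),
\end{equation}
where $\widehat A$ is the characteristic function of the entries on and above the diagonal. Consequently
\begin{equation}\label{compare}
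\Pr[Aw=b]\le\Pr[Zw_J=0,\ Z^Tw_I=0].
\end{equation}
The same proof works after conditioning on entries outside the block $I\times J$ and its transpose. Write $K_G$ for the size of the kernel of $Z$ in $G^m$. By Smith normal form, $Z^T$ has a kernel of the same size. Also $\E K_G^r=\sum_{w\in(G^r)^m}\rho_{1/2}(w)^m$.

\begin{proof}[Proof of Theorem \ref{struct}\textup{(iv)}]
Let $X\le K_G$ count the kernel vectors of $Z$ in $\Theta$. By \eqref{compare}, the sum is at most
\[|G|\,\E[XK_G]\le|G|(\E X)^{1/2}(\E K_G^3)^{1/2}.\]
Apply parts (c) and (a) of Lemma \ref{moments}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{EQ}]
The terms with $Y=0$ in \eqref{fourier} give $\Pr[Uw=b]$. So it suffices to bound $|G|^{-n}\sum_{w,\theta:\,Y\neq0}|\widehat A(Y)|$. Let $Y^\circ$ be the off-diagonal part of $Y$ outside the special block.

Take $m=\lfloor n/2\rfloor$, and choose $I,J$ at random with the special indices in $I$. If $Y^\circ\ne0$, then $Y_{I\times J}\ne0$ with probability at least $1/3$. These terms therefore contribute at most $3|G|$ times the difference between $\E K_G^2$ and its value for a uniform matrix $Z$. This is exponentially small by Lemma \ref{moments}(b).

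Now suppose $Y^\circ=0$, and let $H=\ip w$. For each prime, five coordinates of $w$ generate $H_p$. The restrictions $\theta_i|_{H_p}$ are determined by those at these coordinates and at the special ones. So there are at most $|H|^9(|G|/|H|)^n$ choices of $\theta$. At most $|G|^5e^{-cn}|H|^n$ vectors in $H^n$ have all but $n/10$ coordinates in a proper subgroup. Their total contribution is thus exponentially small.

For every other $w$, choose disjoint sets $T_1,T_2$ of at most $\log_2|G|$ nonspecial indices, each of which generates $H$. Write $h\in H$ as $\sum_{k\in T_1}c_kw_k$. For $i\notin T_1$, we get $\theta_i(h)=-\sum_kc_k\theta_k(w_i)$. Hence $\theta_i(h)=\beta(w_i,h)$ for a biadditive form $\beta$ on $H$. The set $T_2$ gives the same form, so this identity holds for all $i$.

Since $Y$ vanishes on $T_1\times T_2$, the form $\beta$ is antisymmetric. Thus $Y$ is diagonal, and $Y_{ii}=\beta(w_i,w_i)$ is the value at $w_i$ of a character of order at most two. If $Y\ne0$, more than $n/10$ diagonal entries equal $1/2$, and then $\widehat A(Y)=0$.
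\end{proof}

\begin{proof}[Proof of Proposition \ref{HP}]
Fix a small $\delta_1$ in terms of $c_2$ and $\delta$, then a much smaller $\varepsilon_1$, and put $h=\delta_1N$. Suppose that $A$ is nonsingular and that $V=\ker(A\bmod p)\ne0$ has $\nu(V^\perp)\ge e^{-\varepsilon_1N}$, for some $p\ge P$. By Fourier inversion, it suffices to show that this is exponentially unlikely. By Lemma \ref{sparse}(a), we may consider only $V$ whose nonzero vectors have at least $\delta N$ nonzero coordinates.

Draw a family $\mathcal Y$ of $n$ independent vectors from $\nu$ conditioned on $V^\perp$. With probability at least $1/2$, their span modulo $p$ has codimension at most $h$. Choose at most $h$ columns of $A$, independent modulo $p$, which complete this span to $V^\perp$. Enlarge their index set to a set $K$ with $|K|\le2h$ and $A_{K\times K}$ invertible modulo $p$. This is possible because adding an index at which $Ay\ne0$, for a kernel vector $y$ of the current block, lowers the corank by one.

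Add at most six indices to obtain $K'$, so that $K'$ contains the special indices, its complement has even size $2m$, and the columns $F=A_{[n]\times K'}$ together with $\mathcal Y$ certify $(p,V)$. The probability we want is then at most
\begin{equation}\label{weighted}
2\sum_{K,K'}\E_F\sum_{(p,V)}\Pr_{\mathcal Y}[(F,\mathcal Y)\text{ certifies }(p,V)]\,\Pr[AV=0\mid F],
\end{equation}
where the inner sum is over the pairs just described with $A_{K\times K}$ invertible modulo $p$.

Split the complement of $K'$ into $I$ and $J$. Let $H$ be the $n\times n$ matrix with blocks $Z,Z^T$ and zeros elsewhere. By \eqref{compare}, we may replace the last factor in \eqref{weighted} by $\Pr[HV=0]$.

Let $k$ be the largest corank of $Z$ modulo a prime at least $P$. The rank of $(F,H)$ modulo $p$ is at least $|K|+2(m-k)\ge n-2k-6$. So if $HV=0$ and $(F,\mathcal Y)$ certifies $(p,V)$, then $F$, $H$ and at most $2k+7$ members of $\mathcal Y$ certify it. Choose these members and remove their conditioning. For fixed $F$ and $H$, the inner sum is then at most $N(ne^{\varepsilon_1N})^{2k+7}$.

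Moreover, $V$ is not supported on $K'$. So the sum vanishes unless $Z$ or $Z^T$ has a nonzero kernel vector $y$, modulo a prime at least $P$, with $\nu(y^\perp)\ge e^{-\varepsilon_1N}$. Here we used that deleting coordinates of $y$ cannot decrease $\nu(y^\perp)$. Adding one independent row and applying Lemma \ref{iidlarge}, we see that this event has probability at most $2e^{\varepsilon_1N-c_2m}$. The same lemma shows that $k\ge k_0$ has probability at most $e^{-c_2(k_0-1)m}$.

The expectation of the inner sum is therefore at most $e^{-c_2m/2}$. There are only $e^{O(\delta_1\log(1/\delta_1))N}$ choices of $K$ and $K'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diag}]
We begin with a small ball estimate. Let $B$ be a nonsingular $0/1$ matrix in which no $y$ as in Lemma \ref{sparse}(a) exists. Let $T$ have size $t=\delta N/(2L)$, where $L$ is a large even integer. For a uniform $0/1$ vector $x$ and any $c\in\R^T$, we claim that
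\begin{equation}\label{smallball}
\Pr\big[\|(B^{-1}x)_T-c\|\le N^{-12}\big]\le4L^{-t/2}.
\end{equation}

Let $W$ consist of the rows $T$ of $B^{-1}$. For a unit vector $\lambda$, the vector $y=W^T\lambda$ has $By$ supported on $T$. So it has at least $\delta N$ coordinates of size at least $cN^{-7.5}$. Choosing blocks of maximal volume greedily, we find $L$ disjoint $t\times t$ blocks $W_i$ of $W$, each with least singular value at least $N^{-9}$. Gaussian smoothing and H\"older's inequality bound the probability in \eqref{smallball} by
\[e^{1/2}\prod_{i=1}^L\Big(\E\exp\big(-N^{24}\|W_i\zeta\|^2/2\big)\Big)^{1/L},\]
where $\zeta\in\Z^t$ has independent centred $\mathrm{Bin}(L,1/2)$ coordinates. Each expectation is at most $L^{-t/2}+e^{-N^2}$. This proves \eqref{smallball}.

Now let $b=A^{-1}$, and let $\beta$ be the largest size of an entry. If some $|b_{ll}|\ge\beta/2$, take $R=\{l\}$. Otherwise take $R=\{i,l\}$ with $|b_{il}|=\beta$. Then $B=A_{-R}$ is nonsingular, and the entries of $U=B^{-1}A_{R^c\times R}$ have size at most $2$. For $j\notin R$,
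\[b_{jj}=(B^{-1})_{jj}+\sum_{a,c\in R}b_{ac}U_{ja}U_{jc}.\]
Fix $R$, fix $\beta$ to relative accuracy $N^{-60}$, and fix $b_{R\times R}/\beta$ to accuracy $N^{-60}$. There are $N^C$ choices. We may assume that $B$ is as in \eqref{smallball}.

Suppose $|b_{jj}|<N^{-60}\beta$. Then either $|R|=2$ and $|U_{ji}|\le N^{-15}$, or $U_{jl}$ approximately solves a quadratic equation with a nonconstant coefficient of size at least $N^{-15}$. In the latter case it lies in one of two intervals of length $N^{-15}$, which do not depend on column $l$.

So if there are $\xi N$ such indices, then for one column $x$, at least $\xi N/3$ coordinates of $B^{-1}x$ lie in pairs of short intervals independent of $x$. A random $t$-set consists of such coordinates with probability at least $(\xi/6)^t$. By \eqref{smallball}, the probability of this event is at most $N^C(12/\xi)^tL^{-t/2}$. This is exponentially small for large $L$.
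\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

Lemma \ref{reduce}, Lemma \ref{clean} summed over $J$, and Propositions \ref{rich} and \ref{poor} show that $O(\Omega)$ of the $2^N\Omega$ matrices $M$ are singular and nontrivial. They have total probability $O(2^{-N})$.

There are $N+\binom N2$ ways for $M$ to be trivial. Each has probability $2^{-N}$, and any two hold together with probability $O(4^{-N})$. By the Bonferroni inequalities, and since $N=n-1$,
\[q_n=\binom{N+1}22^{-N}+O(2^{-N})=n(n-1)2^{-n}+O(2^{-n}).\qquad\qed\]

\appendix
\section{Proof of Proposition \ref{count}}\label{appA}

The argument follows the strategy of the admissible-column estimate in \cite{OAI}. We need a version that allows a border and depends on $w_A(x)$ rather than on all of $G_A$.

Put $\ell=\log\log N$. For a rational subspace $W\subset\R^m$, let $h(W)$ be the covolume of $W\cap\Z^m$. Part (a) below combines the lemmas ``Robust cube extraction'' and ``Determinant of a robust image lattice'' in \cite[Section 3]{OAI}. Part (b) is a case of the theorem ``Low-height cover'' in \cite[Section 4]{OAI}.

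\begin{theorem}[\cite{OAI}]\label{cover}
Let $m\le N$.

\textup{(a)} Every nonempty $\cA\subset\{0,1\}^m$ has a subset $\cA_0$ such that $W=\operatorname{span}(\cA_0-\cA_0)$ satisfies $|\cA|\le2^{\dim W+N/\ell}$ and $h(W)\le e^{O(N\ell)}$. Moreover, if $\Phi$ is an injective rational affine map on the affine span of $\cA_0$, and $\Phi(\cA_0)$ has diameter at most $3\sqrt N$, then $\Phi(\cA_0)-\Phi(\cA_0)$ generates a lattice of covolume at most $e^{O(N\ell)}$.

\textup{(b)} There is a list of at most $2^{N^2/\ell^3}$ rational subspaces such that every rational $W$ with $h(W)\le e^{N\ell^2}$ has a listed $U$ with $\dim U+\dim W-2\dim(U\cap W)\le N/\ell^3$.
\end{theorem}

Let $\varepsilon'$ be small in terms of $C$ and $\varepsilon$. Call $B$ \emph{typical} if its restriction to $U^\perp$ has nullity at most $N/\ell$ for each listed $U$, and at most $\varepsilon'N$ of its eigenvalues lie in $[-N^{0.4},N^{0.4}]$.

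In a basis of $U^\perp$ in echelon form, the restriction is a principal block of $B$ plus a function of the other entries. So Lemma \ref{corank} bounds the probability that the first condition fails by $2^{N^2/\ell^3+N-N^2/(2\ell^2)}$. The second fails with probability at most $e^{-cN^2}$, by the semicircle law and the concentration of the spectral measure at speed $N^2$ \cite{GZ}.

\medskip\noindent\textbf{Partitioning $\cA$.} Fix the coordinates beyond the $m$th, and fix $Q=\gcd(\operatorname{ord}(x),d_3)$. The prime factors of $d_3$ below $\sqrt N$ give $e^{o(N)}$ choices for $Q$. There are at most $4N$ other prime factors with multiplicity, and $Q\le N^{\eta N}$ uses at most $2\eta N$ of them. So there are at most $2^{\varepsilon N/4}$ choices in all. We next colour the vectors so that all pairings within a colour are killed by $2Q$.

At a prime $p$ where $Q$ has smaller valuation than $d_3$, the element $Qx$ has trivial $p$-part, and there is nothing to do. At any other prime, $Q$ times the pairing is a nondegenerate pairing on a quotient $\Z/p^{a_1}\oplus\Z/p^{a_2}$ of the $p$-part of $G_A$, with $a_2\le a_1$ and $p^{a_2}\mid d_2$. Write $v_p$ for the valuation, and fix lifts of the vectors to $\Z_p^2$.

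For odd $p$, the quadratic form can be diagonalized as a unit times $p^{-a_1}(X^2-\vartheta Y^2)$, with $v_p(\vartheta)=a_1-a_2$. If $\vartheta$ is not a square, both terms are integral on isotropic vectors, and one colour suffices. Otherwise the form is a unit times $p^{-a_1}\ell_+\ell_-$, where $\ell_\pm=X\pm\sqrt\vartheta\,Y$. Isotropy forces $v_p(\ell_\pm)\ge k=(a_1-a_2)/2$. Colour by $\min\{v_p(\ell_+),a_1-k\}$. This uses $a_2+1$ colours, and pairings within a colour are integral.

For $p=2$, factor a lift of the quadratic form over an extension of degree at most two as $\ell_1\ell_2$, with $\ell_1$ primitive. Colour by $\min\{v_2(\ell_1),a_1\}$. This uses $O(a_1+1)$ colours and makes twice each pairing integral. Altogether we have used at most $N^2\tau(d_2)$ colours.

\medskip\noindent\textbf{Bounding one class.} Apply Theorem \ref{cover}(a) to a class, and put $r=\dim W$. On differences, the pairing is given by the leading block $\Xi$ of $A^{-1}$, and $\Xi-B^{-1}$ has rank at most four. The nullity of $B^{-1}$ on $U$ equals that of $B$ on $U^\perp$. By typicality and Theorem \ref{cover}(b), the form $\Xi$ has rank $r'=r-o(N)$ on $W$.

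Fix $z_0\in\cA_0$, and choose a basis of $W$ of maximal volume among the vectors $z-z_0$. Let $c(z)\in[-1,1]^r$ be the coordinates of $z-z_0$, and put $\Phi(z)=(z,c(z))$. Give $W$ the Euclidean metric induced by $\Phi$, and let $\Lambda$ be the lattice generated by the differences. It has covolume at most $e^{O(N\ell)}$. The same bound holds for its quotient by the radical of $\Xi$, since every sublattice has covolume at least one.

In this metric, all eigenvalues of $\Xi$ on $W$ have size at most $N^{C+3}$, and all but $t=\varepsilon'N+4$ have size at most $N^{-0.4}$. So the Gram determinant $D\neq0$ of the quotient satisfies
\[|D|\le e^{O(N\ell)}N^{(C+3)t-0.4(r'-t)}.\]

On the other hand, let $I$ be the index in $\Lambda$ of $\{x\in\Lambda:\Xi(x,\Lambda)\subset\Z\}$. Then $ID$ is an integer. The quotient of $\Lambda$ by this sublattice is a subquotient of $G_A$ killed by $2Q$. Hence
\[I\le\prod_k\gcd(2Q,d_k)\le2^Nw_A(x)^3\le N^{4\eta N}.\]
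Comparing the two bounds gives $r\le10\eta N+O_C(\varepsilon'N)+o(N)$. For small $\eta$ and $\varepsilon'$, each class therefore has at most $2^{\varepsilon N/2}$ elements. \qed

\section{Proof of Lemma \ref{entropy}}\label{appB}

Let $X,X'$ be independent with law $f_s/\sigma_s$ on $\Gamma$, and write $H$ for Shannon entropy. Every $\Gamma$-valued variable $Y$ satisfies $H(Y)\le\log\sigma_s-\E\log f_s(Y)$, with equality for $Y=X$. Since $\E\,\cE(X-X')\le4E$, it follows that
\[H(X-X')\le H(X)+4E.\]

Lift $X,X'$ to $\tilde X,\tilde X'\in(-1/2,1/2]^m$. Given $X-X'$, the vector $\tilde X-\tilde X'$ is determined by one carry in $\{-1,0,1\}$ for each coordinate. The coordinates where $X_j-X'_j$ is at distance at least $1/4$ from $\Z$ number $O(E)$ on average. They contribute $O(E)$ to the conditional entropy.

At any other coordinate, a nonzero carry requires $|\tilde X_j|,|\tilde X'_j|>1/4$. This has probability at most $\pi_j^2$, where $\pi_j=2\E\sin^2\pi X_j$, and so contributes entropy $O(\pi_j)$. Therefore
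\[d:=H(\tilde X-\tilde X')-H(\tilde X)\le CE.\]

The entropic inequality for sums of dilates \cite[Appendix A]{GGMT} states that, for independent identically distributed variables in an abelian group and an integer $p\ge2$,
\[H(\tilde X-p\tilde X')-H(\tilde X)\le Cd\log p.\]
Let $\bar X$ be the image of $X$ in $\Gamma/\Gamma_0$. Since $p\Gamma\subset\Gamma_0$, it is a function of $\tilde X-p\tilde X'$. Multiplication by $p$ is injective on $\R^m$, so
\[H(\tilde X-p\tilde X')\ge H(\bar X)+H(p\tilde X')=H(\bar X)+H(\tilde X).\]
Thus $H(\bar X)\le CE\log p$.

Finally, $f_s$ is the Fourier transform of a probability measure, so its sum over any coset of $\Gamma_0$ is at most its sum over $\Gamma_0$. Zero is therefore a most likely value of $\bar X$, and
\[\frac{\sigma_s(\Gamma_0)}{\sigma_s(\Gamma)}=\Pr[\bar X=0]\ge e^{-H(\bar X)}\ge p^{-CE}.\qquad\qed\]

\end{document}
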